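\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\So}{\mathring{S}}
\newcommand{\G}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title{Positivity Theorems for the Paneitz Energy of Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Paneitz energy of a closed three-manifold is non-negative on functions vanishing at a point, provided that the conformal class contains a metric with $\Ric\le\frac54Rg$. Equality singles out the round sphere. The hypothesis covers non-negative Ricci curvature. It also covers every Yamabe positive class with positive $Q$-curvature, for which the result answers a question of F.~Hang and P.~Yang. The proof rewrites the energy through a conservation law, in a conformal gauge which is singular at the given point. As a consequence, these classes satisfy a Paneitz--Sobolev inequality and contain extremal metrics of constant $Q$-curvature. Finally, using the fourth order analogue of the Einstein tensor, we show that Yamabe positivity alone does not give positivity of the energy.
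\end{abstract}

\section{Introduction}

This paper concerns a positive energy problem for $Q$-curvature which is specific to dimension three. Throughout, $(M,g)$ is a smooth, closed, connected Riemannian three-manifold and $\Delta=\mathrm{div}\,\nabla$. We write $S_g\doteq\Ric_g-\frac14R_g\,g$ for the Schouten tensor and $s_g\doteq\frac14R_g$ for its trace. The $Q$-curvature and the Paneitz operator are
\begin{align}
Q_g&\doteq-\Delta s-2|S|^2+\tfrac32s^2=-\tfrac14\Delta R-2|\Ric|^2+\tfrac{23}{32}R^2,\label{Qdef}\\
P_gu&\doteq\Delta^2u+\mathrm{div}\big((4S-sg)(\nabla u,\cdot)\big)-\tfrac12Q\,u.\nonumber
\end{align}
The \emph{Paneitz energy} $E_g(u)\doteq\int_MuP_gu\,dV_g$ extends continuously to $H^2(M)$. For smooth $u>0$, the total $Q$-curvature of $u^{-4}g$ equals $-2E_g(u)$. The fourth order counterpart of the Yamabe invariant $Y([g])$ is therefore
\begin{equation}\label{Y4}
Y_4([g])\doteq\inf_{u\in H^2,\ u>0}E_g(u)\,\|u^{-1}\|^2_{L^6}=-\frac12\sup_{\hat g\in[g]}\Vol(\hat g)^{\frac13}\int_MQ_{\hat g}\,dV_{\hat g},
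\end{equation}
and its minimisers give metrics of constant $Q$-curvature.

Because of the negative exponent in \eqref{Y4}, even the finiteness of $Y_4$ is not clear. A minimising sequence may approach zero at a point, and what happens then depends on the sign of the energy of the limit. This led F.~Hang and P.~Yang \cite{HY1} to the following two conformally invariant conditions, which make sense since $H^2(M)\subset C^{0,1/2}(M)$:
\begin{itemize}
\item[(NN)] $E_g(u)\ge0$ for every $u\in H^2(M)$ which vanishes at some point;
\item[(P)] $E_g(u)>0$ for every $u\in H^2(M)\setminus\{0\}$ which vanishes at some point.
\end{itemize}
They play the role that the positive mass theorem plays in the Yamabe problem. In particular, (P) implies that $Y_4$ is finite and attained \cite{HY1}.

These conditions have been hard to verify. The case of a positive Paneitz operator was treated in \cite{XY}, the round sphere in \cite{YZ,HY1}, Berger spheres in \cite{HY1}, and metrics close to the round one in \cite{HY5}. In \cite{HY3}, Hang and Yang considered manifolds with
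\begin{equation}\label{HYclass}
Y([g])>0,\qquad Q_g\ge0,\qquad Q_g\not\equiv0,
\end{equation}
and found constant $Q$-curvature metrics on them through a dual variational problem. They showed that, under \eqref{HYclass}, condition (NN), the finiteness of $Y_4$ and the positivity of the second eigenvalue $\lambda_2(P_g)$ are equivalent. They left open whether these properties hold (see also \cite{HY4}). For the positivity of $P_g$ in dimensions $n\ge5$, we refer to \cite{GM,GHL} and to the recent work \cite{Li}.

Our main result gives (NN), with its equality case, under a weak curvature assumption which does not involve the sign of $Q$. When $Y([g])>0$, we denote by $\G_p$ the Green function of $L_g\doteq-\Delta+\frac18R$ with pole $p$.

\begin{theorem}\label{thmMain}
Suppose that the conformal class of $(M^3,g)$ contains a metric $\hat g$ with
\begin{equation}\label{pinch}
\Ric_{\hat g}\le\tfrac54R_{\hat g}\,\hat g .
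\end{equation}
If $u\in H^2(M)$ vanishes at a point $p$, then $E_g(u)\ge0$. Equality holds for some $u\not\equiv0$ if and only if $(M,g)$ is conformal to the round sphere and $u$ is a multiple of $\G_p^{-1}$.
\end{theorem}

Condition \eqref{pinch} holds if $\Ric\ge0$, and more generally if the sum of the two smallest Ricci eigenvalues is non-negative. Positivity of this sum is stable under connected sums \cite{Wolfson}. Hence Theorem \ref{thmMain} applies to a non-empty open set of metrics on every connected sum of spherical space forms and copies of $S^2\times S^1$. It also settles the question of Hang and Yang:

\begin{theorem}\label{thmHY}
If $(M^3,g)$ satisfies \eqref{HYclass}, then $[g]$ contains a metric satisfying \eqref{pinch}. Consequently {\rm(NN)} holds, $\lambda_2(P_g)>0$, and $Y_4([g])$ is finite and attained.
\end{theorem}

More generally, the variational problem \eqref{Y4} is solvable in all the classes of Theorem \ref{thmMain}, whatever the sign of the resulting $Q$-curvature.

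\begin{theorem}\label{thmQ}
Let $(M^3,g)$ be as in Theorem \ref{thmMain}. Then $\lambda_2(P_g)>0$, and $Y_4([g])$ is attained by a smooth metric of constant $Q$-curvature. Every $\hat g\in[g]$ satisfies
\begin{equation}\label{universal}
\Vol(\hat g)^{\frac13}\int_MQ_{\hat g}\,dV_{\hat g}\le\Big(128\pi^2\sqrt{5/6}\Big)^{\frac23}<110 .
\end{equation}
If $(M,g)$ is not conformal to the round sphere, the set of unit volume metrics of constant $Q$-curvature in $[g]$ is compact in the $C^\infty$ topology. It is a single point when $P_g\ge0$.
\end{theorem}

Our approach has some features in common with the work of R.~Avalos, P.~Laurain and N.~Marque \cite{ALM}. They rewrite the fourth order energy of an asymptotically Euclidean (AE) manifold \cite{ALL} by means of the conservation law $\mathrm{div}\,G_{J_g}=0$, where
\[
J_g\doteq-\tfrac12DQ_g^*(1),\qquad G_{J_g}\doteq J_g-\tfrac14Q_g\,g
\]
are the $J$-tensor and the $J$-Einstein tensor of Y.-J.~Lin and W.~Yuan \cite{LY}. They then pass to a preferred gauge at infinity, and deduce that Yamabe positive $J$-flat AE manifolds are Euclidean. Their energy vanishes on every AE three-manifold. We study instead the restriction of $E_g$ to functions vanishing at $p$, which by conformal covariance is an energy on the blow-up of $M$ at $p$. The conservation law needed for Theorem \ref{thmMain} is that of the usual Einstein tensor. The preferred gauge is a conformal metric on $M\setminus\{p\}$ whose Schouten tensor lies on the boundary of a cone. In this gauge the energy is bounded below by a sum of squares, and it can only vanish if the blow-up is Euclidean.

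The idea of preparing a Bochner argument for $P_g$ by a fully nonlinear conformal deformation is due to M.~Gursky and J.~Viaclovsky \cite{GV}, in dimension four (see also \cite{Gursky}). Singular gauges of our type are nonlinear Green functions in the sense of Y.Y.~Li and L.~Nguyen \cite{LN}. We give a direct construction of the one we need.

The tensor $G_{J_g}$ itself governs the converse question, because it is the gradient of the Paneitz energy with respect to the metric. A function of zero energy can be given negative energy, by perturbing the metric, unless the associated metric $u^{-4}g$ is $J$-flat. In the AE setting, $J$-flatness is exactly the case which \cite{ALM} shows to be rigid. We exhibit a function of zero energy for which it fails, and obtain the following.

\begin{theorem}\label{thmCounter}
There is a metric $g$ on $(S^2\times S^1)\#(S^2\times S^1)$ with $Y([g])>0$ which violates {\rm(NN)}. Moreover, for every $N$ there is a closed Yamabe positive three-manifold whose Paneitz operator has at least $N$ negative eigenvalues.
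\end{theorem}

Thus the constant $\frac54$ in \eqref{pinch} cannot be replaced by an arbitrarily large one. We do not claim that it is optimal. Two further questions remain open. The function used in Theorem \ref{thmCounter} changes sign, so it does not decide whether $Y_4$ is finite for every Yamabe positive class. We also do not determine whether the constant in \eqref{universal} can be lowered to its value on the round sphere, which is approximately $100.02$.

In Section 2 we fix notation and state the results we borrow. Section 3 constructs the singular gauge, and Section 4 contains the energy identity and the proof of Theorem \ref{thmMain}. Theorems \ref{thmHY} and \ref{thmQ} are proved in Section 5, and Theorem \ref{thmCounter} in Section 6.

\section{The Paneitz energy on three-manifolds}

For smooth $\rho>0$, the Paneitz operator and its energy transform according to
\begin{equation}\label{cov}
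P_{\rho^{-4}g}v=\rho^7P_g(\rho v),\qquad E_{\rho^{-4}g}(v)=E_g(\rho v).
\end{equation}
Let $\So$ be the traceless part of $S$. Integrating by parts the term $\Delta s$ in \eqref{Qdef}, and using $|S|^2=|\So|^2+\frac13s^2$, we find
\begin{equation}\label{energy0}
E_g(v)=\int_M\Big[(\Delta v)^2+sv\Delta v+\big(\tfrac23sg-4\So\big)(\nabla v,\nabla v)+\big(|\So|^2-\tfrac5{12}s^2\big)v^2\Big]dV_g .
\end{equation}
In particular, $E_g$ is weakly lower semicontinuous on $H^2$ and satisfies
\begin{equation}\label{garding}
c\|v\|_{H^2}^2\le E_g(v)+C\|v\|_{L^2}^2
\end{equation}
for some constants $c,C>0$.

\begin{lem}\label{density}
The space $C_c^\infty(M\setminus\{p\})$ is dense in $\{u\in H^2(M):u(p)=0\}$.
\end{lem}
\begin{proof}
A continuous functional on $H^2$ which annihilates $C_c^\infty(M\setminus\{p\})$ is a distribution in $H^{-2}$ supported at $p$. In dimension three such a distribution is a multiple of $\delta_p$, since $\xi\mapsto q(\xi)(1+|\xi|^2)^{-1}$ is not in $L^2(\R^3)$ for any non-constant polynomial $q$. The claim follows from the Hahn--Banach theorem.
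\end{proof}

The next two results are used only in Section 5. In the first, $\G_p\sim(4\pi\,d(p,\cdot))^{-1}$ near $p$, and we have adjusted the constants to this normalisation.

\begin{theo}[Hang--Yang \cite{HY2}]\label{HYidentity}
Let $Y([g])>0$ and set $b_p\doteq(32\pi^2\G_p)^{-1}$. Then the function $K_p\doteq b_p\,|\Ric_{\G_p^4g}|^2_g\ge0$ is integrable on $M$, and in the sense of distributions
\[
P_gb_p=-\delta_p+K_p .
\]
\end{theo}

\begin{theo}[Ge--Lin--Wang \cite{GLW}]\label{GLW}
Let $(M^3,g)$ be closed, with $R_g>0$ and $\int_M\sigma_2(g)\,dV_g>0$, where
\[
\sigma_2(g)\doteq\tfrac12\big(s^2-|S|^2\big)=\tfrac12\big(\tfrac38R^2-|\Ric|^2\big).
\]
Then $[g]$ contains a metric with $R>0$ and $\sigma_2>0$ everywhere.
\end{theo}

A closely related result, which produces a conformal metric of positive Ricci curvature, is due to G.~Catino and Z.~Djadli \cite{CD}.

\section{Singular conformal gauges}

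For a symmetric $3\times3$ matrix $B$ with largest eigenvalue $\lambda_{\max}(B)$, let
\[
\Phi(B)\doteq4\tr B-\lambda_{\max}(B).
\]
This function is concave and homogeneous of degree one, hence superadditive, and
\begin{equation}\label{trace}
\Phi(B)\le\tfrac{11}3\tr B .
\end{equation}
Since $\Ric=S+sg$, condition \eqref{pinch} says exactly that $\Phi(S_{\hat g})\ge0$.

The Schouten tensor of $g_w\doteq e^{-2w}g$ is
\[
S_w=S+\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g .
\]
In this section we regard it as an endomorphism by means of $g$. Using $g_w$ instead would multiply $\Phi(S_w)$ by a positive factor.

\begin{lem}\label{strict}
If $\Phi(S_g)\ge0$ and $\Phi(S_g)\not\equiv0$, then $\Phi(S_w)>0$ on $M$ for some smooth $w$.
\end{lem}
\begin{proof}
The set $Z\doteq\{\Phi(S_g)=0\}$ is a proper compact subset of $M$. Composing a Morse function with a diffeomorphism, we obtain a function $\tau$ with no critical points on $Z$. For $\psi=e^{\Lambda\tau}$, superadditivity gives
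\[
\Phi(\nabla^2\psi)\ge\Lambda\psi\big(\Phi(\nabla^2\tau)+3\Lambda|d\tau|^2\big),
\]
which is positive near $Z$ when $\Lambda$ is large. Since $\Phi(S_{t\psi})\ge\Phi(S)+t\,\Phi(\nabla^2\psi)-Ct^2$, we may take $w=t\psi$ with $t>0$ small.
\end{proof}

We shall approximate $\Phi$ by the functions
\[
\Phi_\eta(B)\doteq4\tr B-\eta\log\tr e^{B/\eta},\qquad0<\eta\le1 .
\]
They are smooth, concave and invariant under orthogonal conjugation, and they satisfy $\Phi-\eta\log3\le\Phi_\eta\le\Phi$. The derivative
\[
D\Phi_\eta(B)=4I-\frac{e^{B/\eta}}{\tr e^{B/\eta}}
\]
has its eigenvalues in $[3,4]$. For smooth $f\ge0$, the equation
\begin{equation}\label{eqw}
\Phi_\eta(S_w)=fe^w
\end{equation}
is therefore uniformly elliptic, with constants independent of $\eta$. By \eqref{trace}, its solutions satisfy
\begin{equation}\label{scal}
s+\Delta w-\tfrac12|dw|^2=\tr S_w\ge\tfrac3{11}fe^w\ge0 .
\end{equation}

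The gradient bound below is a simple case of the local estimates known for such equations (cf.\ \cite{GW}).

\begin{lem}\label{estimates}
There is $\alpha\in(0,1)$ with the following property. Let $U'\subset\subset U\subset M$ be open, and let $w$ be a smooth solution of \eqref{eqw} on $U$ with $(f+|df|)e^w\le C_0$. Then $\|dw\|_{C^{1,\alpha}(U')}\le C$, where $C$ depends only on $g$, $U$, $U'$ and $C_0$.
\end{lem}
\begin{proof}
Set $W\doteq|dw|^2$ and $a^{ij}\doteq D\Phi_\eta(S_w)^{ij}$, and let $0\le\zeta\le1$ be a cut-off function supported in $U$. We work at a point where $\zeta^2W$ attains a positive maximum. There
\[
\zeta\,\nabla W=-2W\nabla\zeta,\qquad\zeta^2a^{ij}\nabla_i\nabla_jW\le CW .
\]
Differentiating \eqref{eqw} in the direction $\nabla w$ and commuting derivatives, we get
\[
a^{ij}\,\nabla^kw\,\nabla_i\nabla_j\nabla_kw\ge-C\big(1+W+W^{\frac12}|\nabla W|\big).
\]
Since $a^{ij}\nabla_i\nabla_jW\ge6|\nabla^2w|^2+2a^{ij}\nabla^kw\,\nabla_i\nabla_j\nabla_kw$, the number $z\doteq\zeta^2W$ satisfies
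\[
\zeta^4|\nabla^2w|^2\le C\big(1+z^{\frac32}\big).
\]
On the other hand, \eqref{scal} gives $z\le C(1+\zeta^2|\nabla^2w|)$. Hence $z^2\le C(1+z^{3/2})$, and $|dw|$ is locally bounded.

In local coordinates and a smooth orthonormal frame $e(x)$, equation \eqref{eqw} now reads
\[
\Phi_\eta\big(e^TD^2w\,e+\beta(x)\big)=fe^w,
\]
where $\beta$ is bounded and $fe^w$ has bounded Lipschitz norm. As $\Phi_\eta$ is uniformly Lipschitz, $\Phi_\eta(e^TD^2w\,e)$ is bounded. The interior $C^{1,\alpha}$ estimate for uniformly elliptic equations \cite[Chapter 8]{CC}, applied to $w$ minus a constant, then bounds $\beta$ in a H\"older norm. The interior $C^{2,\alpha}$ estimate for concave uniformly elliptic equations with H\"older dependence on $x$ \cite[Chapters 6 and 8]{CC} completes the proof. Neither estimate depends on $\eta$.
\end{proof}

\begin{prop}\label{solve}
Suppose that $\Phi_\eta(S_g)>0$ on $M$. For every smooth $f\ge0$ with $f\not\equiv0$, equation \eqref{eqw} has a smooth solution on $M$.
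\end{prop}
\begin{proof}
We use the continuity method, with $f$ replaced by $f_t\doteq(1-t)\Phi_\eta(S_g)+tf$. At $t=0$, the function $w=0$ is a solution. The linearised operator is elliptic with zero order coefficient $-f_te^w$, which is non-positive and not identically zero. It is thus invertible, by the strong maximum principle and the Fredholm alternative. By Lemma \ref{estimates} and Schauder theory, it remains to bound $w$ uniformly in $t$.

At a minimum of $w$ we have $S_w\ge S$, so $f_te^w\ge\Phi_\eta(S)>0$. This bounds $w$ from below.

For the upper bound, let $\varphi\doteq e^{-w/2}$. By \eqref{scal},
\[
L_g\varphi=\tfrac12(\tr S_w)\varphi\ge\tfrac3{22}f_t\varphi^{-1}.
\]
By \eqref{trace} we have $s>0$, so the Green function of $L_g$ has a positive lower bound $c_0$. It follows that $\min\varphi\ge c_0\int_ML_g\varphi$. The last integral equals $\frac12\int_Ms\varphi$, and it is also at least $\frac3{22}\int_Mf_t\varphi^{-1}$. Therefore
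\[
(\min\varphi)^2\ge c\int_M\varphi\int_Mf_t\varphi^{-1}\ge c\Big(\int_Mf_t^{\frac12}\Big)^2,
\]
which is bounded away from zero for $t\in[0,1]$.
\end{proof}

We can now concentrate the right-hand side of \eqref{eqw} at a point.

\begin{theo}\label{gauge}
Suppose that $\Phi(S_g)>0$ on $M$, and let $p\in M$. There are $w_j\in C^\infty(M)$ converging in $C^2_{\mathrm{loc}}(M\setminus\{p\})$ to a function $w$ such that
\[
\Phi(S_w)=0\quad\text{on }M\setminus\{p\}.
\]
\end{theo}
\begin{proof}
Choose $\eta_j\to0$ with $\Phi_{\eta_j}(S_g)>0$, and non-zero smooth functions $f_j\ge0$ supported in $B_{1/j}(p)$. Let $\hat w_j$ be the solutions given by Proposition \ref{solve}. Fix $q\ne p$ and set $w_j\doteq\hat w_j-\hat w_j(q)$.

Outside $B_{1/j}(p)$ we have $\Phi_{\eta_j}(S_{w_j})=0$, so Lemma \ref{estimates} applies there with $C_0=0$. Since $M\setminus\{p\}$ is connected, the sequence $w_j$ is bounded in $C^{2,\alpha}_{\mathrm{loc}}(M\setminus\{p\})$. A subsequence converges in $C^2_{\mathrm{loc}}$, and the limit solves the equation because $\Phi_{\eta_j}\to\Phi$ uniformly.
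\end{proof}

\section{$E_g$ and the Einstein tensor, proof of Theorem \ref{thmMain}}

We denote by $H\doteq\nabla^2v-\frac13(\Delta v)g$ the traceless Hessian of a function $v$.

\begin{lem}\label{identity}
For any smooth metric $g$ on $M$ and any $v\in C^\infty(M)$,
\begin{equation}\label{SOS}
\begin{split}
E_g(v)=\int_M\Big[&\tfrac{29}{20}\big|H+\tfrac{45}{58}v\So\big|^2+\tfrac1{30}\big(\Delta v-\tfrac{15}2sv\big)^2\\
&+\tfrac3{10}(4sg-S)(\nabla v,\nabla v)+\big(\tfrac{59}{464}|\So|^2-\tfrac{55}{24}s^2\big)v^2\Big]dV_g .
\end{split}
\end{equation}
\end{lem}
\begin{proof}
The Einstein tensor is $G_g=\So-\frac23sg$. Its conservation law $\mathrm{div}\,G_g=0$, applied to the current $v\,G_g(\nabla v,\cdot)$, gives
\begin{equation}\label{bianchi}
0=\int_M\Big[v\langle\So,H\rangle-\tfrac23sv\Delta v+\big(\So-\tfrac23sg\big)(\nabla v,\nabla v)\Big]dV_g .
\end{equation}
Since $\Ric=\So+\frac43sg$, the Bochner formula gives
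\begin{equation}\label{bochner}
0=\int_M\Big[|H|^2-\tfrac23(\Delta v)^2+\big(\So+\tfrac43sg\big)(\nabla v,\nabla v)\Big]dV_g .
\end{equation}
Add $\frac94$ times \eqref{bianchi} and $\frac{29}{20}$ times \eqref{bochner} to \eqref{energy0}. The integrand becomes
\begin{align*}
&\tfrac{29}{20}|H|^2+\tfrac94v\langle\So,H\rangle+|\So|^2v^2+\tfrac1{30}(\Delta v)^2-\tfrac12sv\Delta v-\tfrac5{12}s^2v^2\\
&\qquad+\big(\tfrac{11}{10}sg-\tfrac3{10}\So\big)(\nabla v,\nabla v).
\end{align*}
The last tensor equals $\frac3{10}(4sg-S)$. Completing the two squares yields \eqref{SOS}, because $1-\frac{405}{464}=\frac{59}{464}$ and $\frac5{12}+\frac{15}8=\frac{55}{24}$.
\end{proof}

The gradient term in \eqref{SOS} has a good sign where $\Phi(S)\ge0$, while the last term requires $\So$ to be large compared with $s$. Both requirements are met where $\Phi(S)=0$.

\begin{lem}\label{pointwise}
There is an absolute constant $c_1>0$ such that, at any point where $\Phi(S)=0$, the integrand of \eqref{SOS} is at least $c_1\big(|\nabla^2v|^2+|S|^2v^2\big)$.
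\end{lem}
\begin{proof}
At such a point $4sg-S\ge0$ and $\lambda_{\max}(\So)=\frac{11}3s$. A traceless symmetric $3\times3$ matrix satisfies $\lambda_{\max}^2\le\frac23|\So|^2$, so $s^2\le\frac6{121}|\So|^2$. Hence
\[
\tfrac{59}{464}|\So|^2-\tfrac{55}{24}s^2\ge\big(\tfrac{59}{464}-\tfrac5{44}\big)|\So|^2=\tfrac{69}{5104}|\So|^2 .
\]
The integrand therefore controls $|S|^2v^2$. The two squares in \eqref{SOS} then control $|H|^2$ and $(\Delta v)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
By \eqref{cov} we may assume that $\Phi(S_g)\ge0$. If $\Phi(S_g)\equiv0$, Lemmas \ref{identity} and \ref{pointwise} give $E_g(u)\ge c_1\int_M|\nabla^2u|^2$ for all $u\in H^2$. A function of zero energy is then constant, and it is zero if it vanishes at $p$. Otherwise, by Lemma \ref{strict}, we may assume that $\Phi(S_g)>0$. In particular $R_g>0$.

\medskip\noindent\emph{The inequality.}
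Let $w_j\to w$ be given by Theorem \ref{gauge}, and write $\tilde g\doteq e^{-2w}g$ and $\varphi\doteq e^{-w/2}$. For $u\in C_c^\infty(M\setminus\{p\})$, \eqref{cov} gives
\[
E_g(u)=E_{g_{w_j}}\big(e^{-w_j/2}u\big).
\]
Express the right-hand side by \eqref{SOS}. That formula involves only two derivatives of $w_j$, so we may let $j\to\infty$. By Lemma \ref{pointwise},
\begin{equation}\label{coercive}
E_g(u)\ge c_1\int_{M\setminus\{p\}}\Big(|\tilde\nabla^2v|_{\tilde g}^2+|S_{\tilde g}|_{\tilde g}^2\,v^2\Big)dV_{\tilde g},\qquad v\doteq\varphi u .
\end{equation}
On each compact subset of $M\setminus\{p\}$, the integral on the right is continuous in $u\in H^2$. By Lemma \ref{density} and an exhaustion, \eqref{coercive} holds for every $u\in H^2(M)$ with $u(p)=0$. In particular $E_g(u)\ge0$.

\medskip\noindent\emph{Zero energy means flat.}
Suppose that $E_g(u)=0$ and $u\not\equiv0$. Then $\tilde\nabla^2v=0$ and $vS_{\tilde g}=0$. The first equation shows that $v$ is $C^2$ and that $|\tilde\nabla v|_{\tilde g}$ is constant. Thus $v$ is either a non-zero constant or a function without critical points. In both cases $\{v\ne0\}$ is dense, so $S_{\tilde g}=0$ and $\tilde g=\varphi^4g$ is flat.

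In particular, $\varphi$ is a positive solution of $L_g\varphi=0$ on $M\setminus\{p\}$. By B\^ocher's theorem \cite{GS} and the invertibility of $L_g$, it is a positive multiple of $\G_p$. Hence $(M\setminus\{p\},\tilde g)$ is a flat AE manifold. It is therefore isometric to $\R^3$, and $(M,g)$ is conformal to the round sphere \cite{LP}.

In Euclidean coordinates $x$, the function $v$ is affine and $\varphi$ is comparable to $|x|$ at infinity. Since $u=v/\varphi$ tends to zero at $p$, $v$ is constant. Thus $u$ is a multiple of $\G_p^{-1}$.

Conversely, on the sphere $\G_p^{-1}$ belongs to $H^2$ and vanishes at $p$. As $\G_p^4g$ is flat, \eqref{cov} shows that $P_g\G_p^{-1}=0$ away from $p$. By Lemma \ref{density}, $E_g(\G_p^{-1})=0$.
\end{proof}

\section{Constant $Q$-curvature, proof of Theorems \ref{thmHY} and \ref{thmQ}}

We first show that \eqref{HYclass} forces the scalar curvature of the same metric to be positive. The maximum principle in the proof is that of \cite{HY2}. Potential theory is used for a similar purpose, in higher dimensions, in \cite{Li}.

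\begin{lem}\label{Rpos}
If $(M^3,g)$ satisfies \eqref{HYclass}, then $R_g>0$.
\end{lem}
\begin{proof}
By Theorem \ref{HYidentity}, every $\chi\in C^\infty(M)$ satisfies
\begin{equation}\label{rep}
\chi(p)=\int_MK_p\chi-\int_Mb_p\,P_g\chi .
\end{equation}
Taking $\chi=1$ gives
\begin{equation}\label{rep1}
\int_MK_p=1-\frac12\int_Mb_pQ_g<1 .
\end{equation}
Evaluating \eqref{rep} at a minimum of $\chi$, we obtain a maximum principle: if $\int_Mb_pP_g\chi\le0$ for all $p$, then $\chi\ge0$. In particular $\ker P_g=\{0\}$, so $P_g$ is invertible.

Away from $p$, the equation $L_g\G_p=0$ is equivalent to
\[
\big(\Delta+\tfrac18R\big)b_p=2\,\frac{|\nabla b_p|^2}{b_p}\ge0 .
\]
Since $b_p$ is Lipschitz, this inequality holds on $M$ in the sense of distributions. Given a smooth $\psi\ge0$, solve $P_g\chi=-(\Delta+\frac18R)\psi$. Then $\int_Mb_pP_g\chi\le0$ for all $p$, so $\chi\ge0$. Consequently
\[
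\frac18\int_MR\,\psi=-\int_MP_g\chi=\frac12\int_MQ\,\chi\ge0 .
\]
Hence $R\ge0$, and $R\not\equiv0$ because $Y([g])>0$. Finally, \eqref{Qdef} gives $-\Delta s+\frac32s^2\ge0$, and the strong maximum principle yields $s>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQ}]
Suppose that $\lambda_2(P_g)\le0$. Then $E_g\le0$ on a two-dimensional space of smooth functions, and this space contains some $u\not\equiv0$ with $u(p)=0$. By Theorem \ref{thmMain}, $u$ is a multiple of $\G_p^{-1}$, which is not smooth. Thus $\lambda_2(P_g)>0$.

On the round sphere, $Y_4$ is attained by the round metric \cite{YZ,HY1}, and \eqref{universal} follows. From now on we exclude this case, so that (P) holds.

\medskip\noindent\emph{Existence.}
We recall the argument of \cite{HY1}. Let $u_j>0$ be a sequence with
\[
\|u_j\|_{L^2}=1,\qquad E_g(u_j)\,\|u_j^{-1}\|_{L^6}^2\le C .
\]
H\"older's inequality bounds $\|u_j^{-1}\|_{L^6}$ from below, so $E_g(u_j)$ is bounded above. By \eqref{garding}, a subsequence converges, weakly in $H^2$ and uniformly, to some $u\ge0$ with $\|u\|_{L^2}=1$.

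We claim that $u>0$. If $u(p)=0$, then $u\le C\,d(p,\cdot)^{1/2}$, so $u^{-6}$ is not integrable. Fatou's lemma gives $\|u_j^{-1}\|_{L^6}\to\infty$. Hence $E_g(u)\le\liminf E_g(u_j)\le0$, which contradicts (P).

Applied to a minimising sequence, this claim shows that $Y_4$ is finite and attained at a positive function $u$. After scaling, $u$ solves
\begin{equation}\label{EL}
P_gu=\lambda u^{-7},\qquad\int_Mu^{-6}=1,\qquad\lambda=E_g(u).
\end{equation}
It is smooth by elliptic regularity, and $u^{-4}g$ has constant $Q$-curvature $-2\lambda$.

\medskip\noindent\emph{Uniqueness and compactness.}
Suppose that \eqref{EL} has a solution $u$ with $\lambda\ge0$. Any $\phi\in H^2$ can be written as $\phi=tu+\psi$ with $\int_M\psi u^{-7}=0$, and then
\[
E_g(\phi)=t^2\lambda+E_g(\psi).
\]
The function $\psi$ has a zero, so (P) applies to it. If $\lambda=0$, we conclude that $P_g\ge0$ with kernel $\R u$. Pairing the equation of any other solution with $u$ shows that it lies in this kernel, so it equals $u$. If $\lambda>0$, we conclude that $P_g>0$. Any two solutions can then be rescaled to solve $P_gu_i=u_i^{-7}$, and
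\[
E_g(u_1-u_2)=\int_M(u_1-u_2)(u_1^{-7}-u_2^{-7})\le0
\]
shows that they coincide. This covers the case $P_g\ge0$.

Otherwise, all solutions of \eqref{EL} have $\lambda<0$. Given a sequence $u_j$ of solutions, the claim above applies to $u_j/\|u_j\|_{L^2}$, so a subsequence of these functions converges uniformly to a positive function and is bounded in $H^2$. The constraint in \eqref{EL} then bounds $\|u_j\|_{L^2}$ above and below, and hence bounds $\lambda_j$. Elliptic regularity gives subconvergence in $C^\infty$.

\medskip\noindent\emph{The universal bound.}
We may take $g$ to be the extremal metric, and assume that its constant curvature $Q$ is positive. A metric satisfying \eqref{pinch} has $R\ge0$, and it is flat if $R\equiv0$. In the flat case the Paneitz operator is non-negative, which is incompatible with $Q>0$. Hence $Y([g])>0$, and Lemma \ref{Rpos} gives $s>0$.

At a minimum of $s$, \eqref{Qdef} yields $Q\le\frac56(\min s)^2$. From \eqref{rep1} and from $L_g1=s/2$ we get
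\[
\int_Mb_p\le\frac2Q,\qquad\int_M\G_p\le\frac2{\min s}.
\]
By the Cauchy--Schwarz inequality,
\[
\Vol(g)^2\le32\pi^2\int_Mb_p\int_M\G_p\le128\pi^2\sqrt{5/6}\;Q^{-\frac32},
\]
which is \eqref{universal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmHY}]
By Lemma \ref{Rpos}, $R_g>0$. Since $Q=-\Delta s+4\sigma_2-\frac12s^2$ and $\int_MQ>0$, we have $\int_M\sigma_2>0$. Theorem \ref{GLW} provides a conformal metric with $|S|<s$. For this metric $\Phi(S)>3s>0$, so \eqref{pinch} holds. Theorems \ref{thmMain} and \ref{thmQ} give the remaining statements.
\end{proof}

\section{The $J$-Einstein tensor, proof of Theorem \ref{thmCounter}}

Since $E_g(1)=-\frac12\int_MQ_g\,dV_g$, the definition of $J_g$ gives
\[
\frac{d}{dt}\Big|_{t=0}E_{g+tk}(1)=\int_M\langle G_{J_g},k\rangle\,dV_g .
\]
By \eqref{cov}, the gradient of $g\mapsto E_g(u)$ is therefore $u^{-2}G_{J_{u^{-4}g}}$ wherever $u\ne0$. We need the value of this gradient on the zero set of $u$, where the metric $u^{-4}g$ is singular. The next lemma computes its traceless part when $g$ is flat. Subscripts on functions denote partial derivatives.

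\begin{lem}\label{variation}
Let $U$ be a smooth function on an open set of $\R^3$, and let $k$ be a traceless symmetric tensor with compact support in this set. Then
\[
\frac{d}{dt}\Big|_{t=0}\int\big(UP_{\delta+tk}U\,dV_{\delta+tk}-U\Delta^2U\,dx\big)=\int\langle B(U),k\rangle\,dx,
\]
where
\[
B(U)_{ij}\doteq\tfrac14U(\Delta U)_{ij}+\tfrac54\big(U_i(\Delta U)_j+U_j(\Delta U)_i\big)-U_lU_{lij}+3U_{il}U_{jl}-\tfrac{15}4(\Delta U)U_{ij}.
\]
\end{lem}
\begin{proof}
Up to a divergence, the energy density is
\[
(\Delta U)^2-4\Ric(\nabla U,\nabla U)+\tfrac54R|\nabla U|^2-\tfrac12QU^2 .
\]
As $k$ is traceless, the volume form is unchanged to first order. The other variations are
\begin{gather*}
\dot\Delta U=-\partial_i(k_{ij}U_j),\qquad\dot R=\partial_i\partial_jk_{ij},\qquad\dot Q=-\tfrac14\Delta\dot R,\\
\dot{\Ric}_{ij}=\tfrac12\big(\partial_i\partial_lk_{lj}+\partial_j\partial_lk_{li}-\Delta k_{ij}\big).
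\end{gather*}
After integrating by parts, the derivative in the statement equals
\[
\int k_{ij}\Big[2U_i(\Delta U)_j+2\Delta(U_iU_j)-4\partial_i\partial_l(U_lU_j)+\partial_i\partial_j\big(\tfrac54|\nabla U|^2+\tfrac18\Delta(U^2)\big)\Big]dx .
\]
Expanding the derivatives and symmetrising in $i,j$ gives $B(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCounter}]
We start from a scalar-flat metric which carries a sign-changing function of zero energy, and then perturb it.

\medskip\noindent\emph{The unperturbed metric.}
Consider the rank two Fuchsian Schottky groups which uniformise symmetric hyperbolic pairs of pants. The Hausdorff dimension of their limit sets varies continuously and takes every value in $(0,1)$ \cite{McMullen}. Fix such a group $\Gamma$ whose limit set $\Lambda$ has dimension $\frac12$. After a conjugation, $\Lambda$ is a bounded Cantor subset of a line in the plane $\Pi\doteq\{x_3=0\}\subset\R^3$.

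The group $\Gamma$ acts on $S^3=\R^3\cup\{\infty\}$ by M\"obius transformations, with $x_3\circ\gamma=|\gamma'|\,x_3$. The quotient $M\doteq(S^3\setminus\Lambda)/\Gamma$ is diffeomorphic to $(S^2\times S^1)\#(S^2\times S^1)$.

Let $\mu$ be the Patterson measure on $\Lambda$, which satisfies $\gamma^*\mu=|\gamma'|^{1/2}\mu$ for $\gamma\in\Gamma$ \cite{Patterson}. Following S.~Nayatani \cite{Nayatani}, set
\[
h(x)\doteq\int_\Lambda\frac{d\mu(y)}{|x-y|}.
\]
This function is positive and harmonic on $\R^3\setminus\Lambda$. The identity $|\gamma x-\gamma y|^2=|\gamma'(x)|\,|\gamma'(y)|\,|x-y|^2$ shows that
\begin{equation}\label{equiv}
h\circ\gamma=|\gamma'|^{-\frac12}h .
\end{equation}
Hence $g_0\doteq h^4\delta$ and $u_0\doteq x_3h^2$ descend to a smooth scalar-flat metric and a smooth sign-changing function on $M$.

Let $U\doteq x_3h$. Then $\Delta U=2h_3$ is harmonic, so \eqref{cov} gives $P_{g_0}u_0=h^{-7}\Delta^2U=0$. In particular $E_{g_0}(u_0)=0$.

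\medskip\noindent\emph{The two gradients.}
Let $k$ be traceless and supported in a small ball which embeds in $M$. Set $g_t\doteq h^4(\delta+tk)$ on this ball and $g_t\doteq g_0$ elsewhere. By \eqref{cov} and Lemma \ref{variation},
\begin{equation}\label{dE}
\frac{d}{dt}\Big|_{t=0}E_{g_t}(u_0)=\int\langle B(U),k\rangle\,dx .
\end{equation}

The first eigenvalue $\nu(t)$ of $L_{g_t}$ is simple, and $\nu(0)=0$ with constant eigenfunction. The tensor $\Ric_{g_0}$ is the traceless part of $-2h^{-2}T$, where
\[
T\doteq h\nabla^2h-3\,dh\otimes dh=-\tfrac12h^4\,\nabla^2(h^{-2})
\]
and derivatives are Euclidean. Therefore
\begin{equation}\label{dnu}
\nu'(0)=-\frac1{8\Vol(g_0)}\int_M\langle\Ric_{g_0},h^4k\rangle_{g_0}\,dV_{g_0}=\frac1{4\Vol(g_0)}\int\langle T,k\rangle\,dx .
\end{equation}

Let $a,b\in\{1,2\}$. On $\Pi\setminus\Lambda$ we have
\[
U=U_a=U_{ab}=0,\qquad U_3=h,\qquad U_{3a}=h_a,\qquad U_{3ab}=h_{ab}.
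\]
It follows that
\begin{equation}\label{opposite}
B(U)_{ab}=-hh_{ab}+3h_ah_b=-T_{ab}\qquad\text{on }\Pi\setminus\Lambda .
\end{equation}

We claim that the $2\times2$ matrix $(T_{ab})$ is not a multiple of the identity at every point of $\Pi\setminus\Lambda$. If it were, the restriction of $h^{-2}$ to the connected dense set $\Pi\setminus\Lambda$ would have pure trace Hessian. It would then agree with a polynomial
\[
q(x)=c_2|x|^2+\langle\xi,x\rangle+c_0,
\]
which is non-negative on $\Pi$ and not identically zero. Such a polynomial has at most one zero. But \eqref{equiv} gives $q(\gamma^nx)=|(\gamma^n)'(x)|\,q(x)$ for a generator $\gamma$ and all $n\in\mathbb Z$. Letting $n\to\pm\infty$, we see that $q$ vanishes at both fixed points of $\gamma$. This contradiction proves the claim.

\medskip\noindent\emph{The perturbation.}
Choose $x_0\in\Pi\setminus\Lambda$ at which the traceless part $k_0$ of $(T_{ab})$ is non-zero. Extend $k_0$ by zeros to a constant traceless $3\times3$ matrix. By \eqref{opposite},
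\[
\langle T,k_0\rangle(x_0)=|k_0|^2>0,\qquad\langle B(U),k_0\rangle(x_0)=-|k_0|^2<0 .
\]
Take $k=\chi k_0$, where $\chi\ge0$ is a bump function supported close to $x_0$. By \eqref{dE} and \eqref{dnu}, for small $t>0$ we have $\nu(t)>0$ and $E_{g_t}(u_0)<0$. Thus $Y([g_t])>0$. Since $u_0$ has zeros, $g_t$ violates (NN).

For the last statement, choose $g\in[g_t]$ with $R_g>0$, and let $p$ be a zero of $u_0$. By \eqref{cov} and Lemma \ref{density}, there is $u\in C_c^\infty(M\setminus\{p\})$ with $E_g(u)<0$. Attach $N$ copies of $(M,g)$ to a round sphere by connected sums at $p$. By \cite{GL}, the result carries a metric of positive scalar curvature which agrees with $g$ on the $N$ copies of $\operatorname{supp}u$. The $N$ copies of $u$ have disjoint supports, so they span a space on which the energy is negative definite.
\end{proof}

\end{document}
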